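\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\pa}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\inte}{\operatorname{int}}

\title[Rational SFT for Legendrian submanifolds]
{Rational Symplectic Field Theory\\ for Legendrian submanifolds of $P\times\R$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
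We construct rational Symplectic Field Theory, with no restriction on positive punctures, for closed spin Legendrian submanifolds of any dimension in the contactization of a Liouville manifold. The theory consists of a series $H$ of cyclic words, in Reeb chord variables and cohomology variables, which satisfies $\{H,H\}=0$. Up to changes of variables and stabilization, $H$ is a Legendrian isotopy invariant. It contains the Chekanov--Eliashberg differential and a signed version of Ekholm's count of admissible disks, and it gives an invariant spectral sequence with infinitely many filtration levels, also for connected submanifolds. No abstract perturbations are used.
\end{abstract}

\maketitle

\section{Introduction}
Let $(P,\lambda)$ be a Liouville manifold of dimension $2n\ge2$ (i.e., the completion of a compact exact symplectic manifold with convex boundary) and write $\omega=d\lambda$. The {\em contactization} of $P$ is $P\times\R$ with the contact form $dz-\lambda$. Examples are $\R^{2n+1}$ and $1$-jet spaces of closed manifolds. A closed Legendrian submanifold $\Lambda\subset P\times\R$ projects to an immersed exact Lagrangian $\bar\Lambda\subset P$, and its Reeb chords lie over the multiple points of $\bar\Lambda$. We call $\Lambda$ {\em chord generic} if these are all transverse double points. Throughout, $\Lambda$ has an orientation and a spin structure, which are carried along by isotopies.

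Symplectic Field Theory (SFT) \cite{EGH} seeks invariants of $\Lambda$ in counts of holomorphic curves with positive and negative punctures at Reeb chords. Disks with one positive puncture give the Chekanov--Eliashberg algebra \cite{Ch,EES}. Rational SFT should count disks with any number of positive punctures. The obstacle is boundary bubbling: such a disk can split, in codimension one, into two disks which meet at an ordinary point of $\bar\Lambda$.

Ekholm \cite{E} avoids this by dividing the components of $\Lambda$ into $k$ pieces and keeping only {\em admissible} disks, whose boundaries visit each piece at most once. He obtains an invariant spectral sequence over $\Z_2$ with $k$ filtration levels \cite[Theorem 1.2]{E}. An admissible disk has at most $k$ positive punctures, hence only one if $\Lambda$ is connected. Other disks are reached by applying the theory separately to each link of parallel copies of $\Lambda$. For knots and links in $\R^3$, Ng \cite{Ng1,Ng2} counts all disks, with a correction from string topology as proposed in \cite{CL}. In this paper we remove the admissibility condition in every dimension, and we prove invariance of the Hamiltonian itself as well as of its spectral sequence.

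To state the results, take letters $p_c$ and $q_c$ for each Reeb chord $c$, and letters $x$ which are linear coordinates on $H^\ast(\Lambda;\Q)$. Cyclic words in these letters carry the necklace bracket, which contracts $p_c$ with $q_c$ and contracts two letters $x$ by Poincar\'e duality. A {\em system} is an infinite collection of generic parallel copies of $\Lambda$ together with suitable almost complex structures, see Subsection \ref{s:systems}. We regard each copy as a piece. For a series $H$ of cyclic words, let $\tr H$ be the sum of all admissible ways of assigning copies to the sides of its words. A word with several positive punctures becomes admissible when its sides are put on distinct copies, so $\tr H$ determines $H$.

\begin{thm}\label{t:1}
Let $\Lambda\subset P\times\R$ be a closed, spin, chord generic Legendrian submanifold. There is a series of cyclic words with rational coefficients
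$$
H=H_0+H_1+H_2+\cdots,\qquad \{H,H\}=0,
$$
where the words of $H_r$ have $r$ letters $p$, with the following properties.
\begin{itemize}
\item[(a)] For every system, the count of rigid admissible disks on the copies is gauge equivalent to $\tr H$ plus an acyclic quadratic term, in a normal frame. This determines $H$ up to gauge transformations and linear changes of letters.
\item[(b)] $H_0$ involves only the letters $x$ and begins with the cubic form of the cup product. The part $H_1|_{x=0}$ is the Chekanov--Eliashberg differential over $\Q$ of a small perturbation of $\Lambda$.
\item[(c)] For every subdivision of $\Lambda$ into pieces, the admissible part of $H|_{x=0}$ is gauge equivalent to the signed count of rigid admissible disks in $P$ on a small perturbation of $\Lambda$.
\end{itemize}
\end{thm}

Gauge transformations are defined in Subsection \ref{s:alph}. A normal frame identifies the letters of $\Lambda$ with letters of the copies, see Subsection \ref{s:normal}. Two Hamiltonians are {\em stably equivalent} if they are related by gauge transformations, linear changes of letters, and additions of a term $p_aq_b$ in new letters, see Definition \ref{d:stable}.

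\begin{thm}\label{t:2}
The stable equivalence class of $H$ is independent of all choices and is invariant under Legendrian isotopies of $\Lambda$.
\end{thm}

Let $\V(\Lambda)$ be the $\Z_2$-graded space of series of cyclic words with at least one letter $p$, having finitely many terms for each given number of letters $p$ and $x$. Filter it by the number of letters $p$, and give it the differential $\{H,\cdot\}$.

\begin{cor}\label{c:ss}
The filtered chain homotopy type of $\V(\Lambda)=F^1\supset F^2\supset\cdots$, and hence its spectral sequence from the first page on, is a Legendrian isotopy invariant.
\end{cor}

The proofs are completed in Section \ref{S:proofs}. They rest on two facts. First, the admissible counts on infinitely many copies can be made independent of which copies are used. This is a cyclic analogue of Efimov's theorem \cite{Ef} on the $A_\infty$-pre-categories of \cite{KS}. We follow his scheme of obstruction theory and of coning off with a new object, adapted to cyclic symmetry and to punctures at double points of a single copy. Second, one system can serve for two nearby Legendrian submanifolds, even across the birth of a pair of chords. Invariance therefore follows from uniqueness, and no disks of negative dimension need to be analyzed.

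Several other constructions are related to ours. Avdek \cite{Av} organizes admissible disks into a filtered algebra and proves its stable tame invariance. Akaho and Joyce \cite{AJ} use Kuranishi structures to define an $A_\infty$-algebra of an immersed Lagrangian on the space dual to our letters, and Fukaya \cite{F} obtains cyclic symmetry for embedded Lagrangians. Calabi--Yau structures in Legendrian contact homology are constructed in \cite{Le} for displaceable spheres and in \cite{Che,MS} for knots. Annuli are counted for knots in \cite{Du}.

In other respects our setting is narrower than that of \cite{E}. We treat neither cobordisms nor general contact manifolds, we do not record homotopy classes of disks, and we need characteristic zero. We have also not compared $H$ with Ng's Hamiltonian when $n=1$.

Section \ref{S:words} sets up the algebra of cyclic words, and Section \ref{S:remove} removes the dependence on copies. Section \ref{S:ham} defines $H$, and Section \ref{S:def} compares the Hamiltonians of nearby submanifolds. Appendix \ref{A:A} constructs convex neighborhoods of $\bar\Lambda$, and Appendix \ref{A:B} treats holomorphic disks.

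\section{The Lie algebra of cyclic words}\label{S:words}
This section introduces two Lie algebras. The one in Subsection \ref{s:alph} will contain $H$. The one in Subsection \ref{s:labels} will contain the count of disks on parallel copies.

\subsection{Alphabets and Hamiltonians}\label{s:alph}
Fix a finite set of {\em vertices}, an abelian group $\Gamma$, and a homomorphism $\A\colon\Gamma\to\R$ called the {\em action}. Put
$$
\Gamma_+=\{0\}\cup\{\gamma\in\Gamma\colon\A(\gamma)>0\}.
$$
An {\em alphabet} is a finite dimensional $\Q$-vector space $W$ graded by parity in $\Z_2$, by {\em degree} in $\Gamma$, and by pairs (source, target) of vertices. Its homogeneous elements are {\em letters}. It carries a non-degenerate pairing with $\{a,b\}=-(-1)^{|a||b|}\{b,a\}$, which vanishes unless $a$ and $b$ have opposite degrees, opposite directions, and parities with sum $n$. We require that letters of non-zero degree have non-zero action. A letter has {\em type} $p$, $x$, or $q$, and {\em weight} $2$, $1$, or $0$, according as its action is positive, zero, or negative.

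A {\em cyclic word} is a tensor product of letters which form a closed path, taken up to rotation with the Koszul sign. The spaces between consecutive letters are its {\em sides}. Its degree and weight are the sums of those of its letters, and its parity is $n$ plus the sum of their parities. The necklace bracket of two words is the sum, over letters $a$ of the first and $b$ of the second, of $\{a,b\}$ times the word obtained by deleting $a$ and $b$ and splicing the remainders, with the Koszul sign. It is an even Lie superbracket \cite{K,Gi}. Degree, weight minus $2$, and length minus $2$ are additive under it.

Let $\g(W)$ be the Lie algebra of formal series of words with degree in $\Gamma_+$ and weight at least $2$. The second condition excludes only the words consisting of one letter of type $x$. A word in $\g(W)$ with no letter of type $p$ has only letters of type $x$.

Choose $\eta>0$ so that $2\eta$ is smaller than every positive action of a word of length at most $2$. The {\em order} of a word of degree $\gamma$ and length $\ell$ is
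$$
\A(\gamma)+\eta(\ell-2).
$$
Order is additive under the bracket, and on $\g(W)$ it takes finitely many values below any bound. It equals $0$ if $(\gamma,\ell)=(0,2)$, equals $\eta$ if $(\gamma,\ell)=(0,3)$, and exceeds $\eta$ otherwise. We write $H^{(2)}$ and $H^{(3)}$ for the parts of a series $H$ of order $0$ and $\eta$.

A {\em Hamiltonian} is an odd $H\in\g(W)$ with $\{H,H\}=0$. It is {\em minimal} if $H^{(2)}=0$. A {\em gauge transformation} is an automorphism $e^{\ad G}$, where $G\in\g(W)$ is even and $G^{(2)}=0$. These form a group by the Campbell--Hausdorff formula, and they preserve $H^{(2)}$. We write $\sim$ for gauge equivalence.

\begin{dfn}\label{d:stable}
{\em Stable equivalence} of Hamiltonians is generated by the following operations.
\begin{itemize}
\item[(i)] Gauge transformations.
\item[(ii)] Linear isomorphisms of alphabets which take one Hamiltonian to the other and preserve parities, vertices, types, and pairings. They need not preserve $\Gamma$ or the action.
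\item[(iii)] Replacing $H$ by $H+p_aq_b$. Here $q_a,q_b$ are new letters of type $q$ and of opposite parities, $p_a,p_b$ are their duals, and all four are orthogonal to $W$.
\end{itemize}
\end{dfn}

\subsection{Labels and admissible words}\label{s:labels}
Let $S$ be a countably infinite set of {\em labels}. A {\em labeled alphabet} $C$ is a family of finite dimensional spaces $C_{ij}$, $i,j\in S$, graded as above with all degrees in one finite set, and with pairings as above between $C_{ij}$ and $C_{ji}$. Letters in $C_{ii}$ are {\em pure} and the others are {\em mixed}. We require that no pure letter has type $x$. Consecutive letters of a word must have matching labels, so that every side has a label.

\begin{dfn}
A labeled word of weight at least $2$ is {\em admissible} if one of the following holds.
\begin{itemize}
\item It has one label, one letter of type $p$, and its other letters have type $q$.
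\item It has at least two labels, the sides with any given label are cyclically consecutive, and all its pure letters have type $q$.
\end{itemize}
We call these words {\em pure} and {\em mixed}, respectively.
\end{dfn}

For words without letters of type $x$ this is the condition of \cite[Definition 2.1]{E}, with labels as pieces.

\begin{lma}\label{l:ideal}
Let $w'$ and $w''$ be labeled words of weight at least $2$, in which we allow pure letters of type $x$. If splicing them at a pair of letters of opposite degrees gives an admissible word $w$, then both are admissible.
\end{lma}

\begin{proof}
The two words arise by cutting $w$ at two sides, with labels $i$ and $j$, and closing each part with one new letter. If $i\ne j$, both are mixed and admissible. If $i=j$, one part consists of pure letters of type $q$, possibly none. Its closure has weight at least $2$, so its new letter has type $p$ and it is admissible. The other word is $w$ with this part replaced by one pure letter of type $q$.
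\end{proof}

Let $\g_S(C)$ be the space of formal series of admissible words with degree in $\Gamma_+$. By Lemma \ref{l:ideal}, it is a Lie algebra if non-admissible words are discarded from brackets. Each coefficient of a bracket is a finite sum, since a word can be cut in finitely many ways. The notions of Subsection \ref{s:alph} carry over. Restriction to the words which use only a given set of labels, or of pairs (vertex, label), is a homomorphism.

An alphabet $W$ gives a labeled alphabet $W_S$, equal to $W$ for $i\ne j$ and to the span of the letters of types $p$ and $q$ for $i=j$. Summing over admissible labelings defines
$$
\tr\colon\g(W)\to\g_S(W_S).
$$
The sum over all labelings respects brackets, so $\tr$ is a homomorphism by Lemma \ref{l:ideal}. It is injective, since labelings with distinct labels on all sides are admissible.

\section{Removing the labels}\label{S:remove}
We show that a labeled Hamiltonian comes from an unlabeled one as soon as its cubic part does and has a unit. Subsection \ref{s:obstr} contains the obstruction theory, and Subsection \ref{s:unit} shows that the obstructions vanish.

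\subsection{Obstruction theory}\label{s:obstr}
The first lemma is a form of the Goldman--Millson argument \cite{GM}.

\begin{lma}\label{l:GM}
Let $\fb=\prod_{\mu\ge0}\fb_\mu$ be a Lie superalgebra over $\Q$, graded by an order which takes finitely many values below any bound, and let $\fa=\prod\fa_\mu$ be a subalgebra. Let $\Theta\in\fb_\nu$ be odd, with $\{\Theta,\Theta\}=0$ and $\{\Theta,\fa\}\subset\fa$. Assume that $(\fb/\fa,\{\Theta,\cdot\})$ has no cohomology in positive order. Then every Hamiltonian in $\Theta+\fb_{>\nu}$ is gauge equivalent to one in $\Theta+\fa_{>\nu}$, which is unique up to gauge transformations from $\fa_{>0}$.
\end{lma}

\begin{proof}
Let $K\in\Theta+\fb_{>\nu}$ be a Hamiltonian, and let $\mu>\nu$ be least with $K_\mu\notin\fa$. The part of $\{K,K\}=0$ of order $\mu+\nu$ shows that $\{\Theta,K_\mu\}\in\fa$. Hence $K_\mu-\{\Theta,G\}\in\fa$ for some even $G\in\fb_{\mu-\nu}$, and $e^{\ad G}K-\Theta$ lies in $\fa$ through order $\mu$. Repeat this. The orders of the elements $G$ tend to infinity, so the composition converges.

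Next let $e^{\ad G}K=K'$ with $K,K'\in\Theta+\fa_{>\nu}$, and let $\mu>0$ be least with $G_\mu\notin\fa$. The part of this equation of order $\mu+\nu$ gives $\{\Theta,G_\mu\}\in\fa$. Hence $G_\mu-\{\Theta,B\}\in\fa$ for some odd $B\in\fb_{\mu-\nu}$. The element $\{K,B\}$ has order at least $\mu$ and commutes with $K$. So $e^{\ad G}e^{-\ad\{K,B\}}$ also takes $K$ to $K'$, and its Campbell--Hausdorff logarithm lies in $\fa$ through order $\mu$. Repeat this and pass to the limit.
\end{proof}

For a Hamiltonian $K\in\g_S(C)$, the operator $\{K^{(2)},\cdot\}$ acts letter by letter, through a differential on each $C_{ij}$ which preserves degrees. The next lemma is a labeled version of the decomposition theorem for cyclic $A_\infty$-algebras \cite{Ka}.

\begin{lma}\label{l:split}
Let $C=C'\oplus U$ be an orthogonal decomposition such that $K^{(2)}$ involves only letters of $U$ and $U$ is acyclic. Then $K\sim K^{(2)}+K'$ for a minimal Hamiltonian $K'\in\g_S(C')$. It is unique up to gauge transformations, and its cubic part of degree $0$ is $K^{(3)}|_{U=0}$. The same holds without labels.
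\end{lma}

\begin{proof}
Admissibility depends only on labels and types. Therefore $\g_S(C)/\g_S(C')$ is a product of coinvariants, under finite groups, of tensor products of complexes with an acyclic factor. It is acyclic, and Lemma \ref{l:GM} applies with $\Theta=K^{(2)}$ and $\nu=0$. We have $\{K',K'\}=0$ since $K^{(2)}$ commutes with $K'$. A gauge transformation changes $K^{(3)}$ by $\{G^{(3)},K^{(2)}\}$, which vanishes at $U=0$.
\end{proof}

\subsection{Unital cubic terms}\label{s:unit}
Let $A$ be the dual of $W$ with parity reversed. We give its elements the degrees and types of their dual letters. An odd cubic $\Theta\in\g(W)$ of degree $0$ is the same as a product on $A$ for which the pairing is invariant, and $\{\Theta,\Theta\}=0$ is associativity. In that case $\{\Theta,\cdot\}$ is dual to the boundary in Connes' complex of cyclic words in $A$, which multiplies adjacent entries \cite{K,Lo}. We call $\Theta$ {\em unital} if $A$ is associative and has a unit. The unit is a sum $\sum_v e_v$ of idempotents of degree $0$, one at each vertex.

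\begin{lma}\label{l:key}
If $\Theta$ is unital, then $\g_S(W_S)/\tr\g(W)$, with differential $\{\tr\Theta,\cdot\}$, has no cohomology in positive order.
\end{lma}

\begin{proof}
Fix a degree $\gamma\in\Gamma_+$. In this degree $\tr$ is dual to the surjection $\phi\colon\mathcal C_S\to\mathcal C$ which forgets labels. Here $\mathcal C$ is spanned by cyclic words in $A$, and $\mathcal C_S$ by admissible labeled ones. If $\gamma=0$, the words of length one are missing from both complexes. We put them back, in $\mathcal C_S$ with any one label, and count them as admissible in this proof. By Lemma \ref{l:ideal}, $\mathcal C_S$ is now a subcomplex of the complex of all labeled words. It suffices to show that $\phi$ is a quasi-isomorphism of the enlarged complexes. Indeed, the kernel of the original $\phi$ then has homology only in degree $0$ and length $2$, that is, in order $0$.

Choose a homogeneous basis of $A$ containing the $e_v$. Filter both complexes by the number $m$ of entries which are not among the $e_v$. The filtration is finite in each length, and the associated graded boundary consists of the multiplications by the $e_v$. We check that $\phi$ is a quasi-isomorphism for each $m$.

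Suppose $m\ge1$. The graded complex consists of the $\Z_m$-coinvariants of a direct sum, over the closed sequences $(a_1,\dots,a_m)$ of other entries, of the following complexes. A generator is an admissible tuple $(\sigma_1,\dots,\sigma_m)$, where $\sigma_r$ is the non-empty sequence of labels on the sides between $a_r$ and $a_{r+1}$. The boundary $\pa$ is the tensor product of simplicial boundaries: it deletes one label from a sequence of length at least two. The unlabeled complex is the $m$-th tensor power of the singular chain complex of a point. Since coinvariants are exact over $\Q$, we must show that the augmentation of the labeled complex is a quasi-isomorphism onto $\Q$.

As $\A(\gamma)\ge0$, some $a_r$ is not of type $q$. Renumber so that it is $a_1$. Given a cycle, choose distinct labels $s_1,\dots,s_m$ which do not occur in it. Let $h_r$ put $s_r$ in front of $\sigma_r$, with the Koszul sign. Let $\pi_r$ replace $\sigma_r$ by $(s_r)$ if $\sigma_r$ has length one, and be zero otherwise. Then
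$$
\pa h_r+h_r\pa=1-\pi_r.
$$
If $s_r$ does not occur in a generator, then $h_r$, and hence $\pi_r$, preserves its admissibility unless $a_r$ is a pure letter of type $q$. This exception does not arise for $r=1$. For $r>1$ it does not arise after $\pi_{r-1}$ has been applied, since $a_r$ is then mixed. So the cycle is homologous to its image under $\pi_m\cdots\pi_1$. This image is its augmentation times $((s_1),\dots,(s_m))$, as required.

Suppose $m=0$ and fix a vertex. We use Connes' periodic resolution \cite[Section 2.1]{Lo}, whose columns are alternately the complexes of linear words with the boundaries $b$ and $b'$. The labeled linear words are the non-empty sequences of distinct labels. The boundary $b$ deletes any label, and $b'$ deletes any label but a distinguished one. Inserting a new label as above shows that the homology is $\Q$, in length one, for $b$, and is zero for $b'$. The same holds without labels. Thus $\phi$ is a quasi-isomorphism on every column, and hence on cyclic words.
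\end{proof}

\begin{dfn}
A {\em frame} for a Hamiltonian $K\in\g_S(C)$ is an alphabet $W$ and an orthogonal decomposition $C=W_S\oplus U$ as in Lemma \ref{l:split}, such that $K^{(3)}|_{U=0}=\tr\Theta$ for some $\Theta\in\g(W)$. The frame is {\em unital} if $\Theta$ is.
\end{dfn}

\begin{prp}\label{p:model}
Given a unital frame for $K$, there is a minimal Hamiltonian $H\in\g(W)$, unique up to gauge transformations, such that
$$
K\sim K^{(2)}+\tr H.
$$
It satisfies $H^{(3)}=\Theta$. If all words of $K$ have degrees in a submonoid $M\subset\Gamma_+$, then $H$ and the generator of the gauge transformation can be chosen with degrees in $M$.
\end{prp}

\begin{proof}
Apply Lemma \ref{l:split}, and then Lemma \ref{l:GM} with $\fb=\g_S(W_S)$, $\fa=\tr\g(W)$, and leading term $\tr\Theta$. The hypothesis holds by Lemma \ref{l:key}. In both steps the differential preserves degrees, so the same arguments apply to the subalgebras with degrees in $M$.
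\end{proof}

We call $H$ the {\em model} of $K$ in the given frame.

\section{The Hamiltonian of a Legendrian submanifold}\label{S:ham}
In Subsection \ref{s:systems} we count disks on parallel copies. In Subsection \ref{s:normal} we obtain a unital frame from Floer cohomology, and in Subsection \ref{s:indep} we show that the model does not depend on the copies.

\subsection{Convex neighborhoods and systems}\label{s:systems}
Call $\Lambda$ {\em almost generic} if it is chord generic, or fails to be so only by one birth-death tangency or, when $n=1$, by one triple point with pairwise transverse branches. In a generic Legendrian isotopy all members are almost generic, and all but finitely many are chord generic.

Let $\Lambda$ be almost generic. The vertices will be its components. Let $D\subset\Lambda$ be the set of Reeb chord endpoints, and put $\Gamma=\Z^D$ and $\A([d])=z(d)$. A chord $c$ from $c^-$ up to $c^+$ has degree $\gamma_c=[c^+]-[c^-]$.

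Extend the projection of $\Lambda$ to a symplectic immersion $\iota\colon T\to P$ of a thin open disk bundle $T\subset T^\ast\Lambda$. Distinct points $u,u'\in T$ with the same image lie near distinct points $d,d'\in D$ with the same image. Put $\gamma(u,u')=[d]-[d']$, and put $\gamma(u,u)=0$. The identifications $(u,\delta)\sim(u',\delta+\gamma(u,u'))$ turn $T\times\Gamma$ into a covering of $\iota(T)$ with deck group $\Gamma$.

\begin{dfn}
A {\em convex neighborhood} of $\bar\Lambda$ is a compact domain $N\subset\iota(T)$ with $\bar\Lambda\subset\inte N$, together with a primitive $\lambda_N$ of $\omega$ on $\iota(T)$, such that the following hold. The form $\lambda_N$ pulls back to zero on $\Lambda$, its Liouville field points outward along $\pa N$, and there is a function $\zeta$ on $T$ with
\begin{equation}\label{e:zeta}
\iota^\ast(\lambda-\lambda_N)=d\zeta,\qquad
\zeta(u)-\zeta(u')=\A(\gamma(u,u'))\ \text{ if }\iota(u)=\iota(u').
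\end{equation}
\end{dfn}

Arbitrarily small convex neighborhoods exist by Lemma \ref{l:nbhd}. Fix one. A {\em parallel copy} of $\Lambda$ is the nearby Legendrian lift of $\iota(\operatorname{graph}df)$, where $f$ lies in a convex open $C^1$-neighborhood of $0$. We take this neighborhood so small that the copies project into $\inte N$, and that at a double point of a copy the height difference has the sign of $\A(\gamma(u,u'))$.

A {\em system} for $(\Lambda,N)$ consists of copies given by functions $f_i$, $i\in S$, and of almost complex structures as in Subsection \ref{s:J}. The copies must be in {\em general position}: the projection of any finite union has only transverse double points.

A {\em corner} from $i$ to $j$ is a pair $(u,u')\in\operatorname{graph}df_i\times\operatorname{graph}df_j$ with $\iota(u)=\iota(u')$, where $u\ne u'$ if $i=j$. Its degree is $\gamma(u,u')$. The corners span a labeled alphabet $C$, whose parities and pairing are described in Subsection \ref{s:signs}. Corners of type $x$ are critical points of $f_i-f_j$, and the others lie near Reeb chords of $\Lambda$.

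A holomorphic disk in $P$ whose sides lift to the copies, jumping from $u$ to $u'$ at a corner $(u,u')$, determines a labeled word. Let $K$ be the signed sum of the words of all rigid disks whose word is admissible. By Lemmas \ref{l:confine} and \ref{l:master}, $K$ is a Hamiltonian in $\g_S(C)$, and the disks of degree $0$ are exactly those contained in $N$.

\subsection{Normal frames}\label{s:normal}
Let $\tilde N$ be the part of the $\Gamma$-covering over $N$, divided by $4\Gamma$. It is a compact Liouville domain. For $\gamma\in\Gamma/4\Gamma$, the zero section and the graph of $df_i$ in $T\times\{\gamma\}$ give {\em embedded} closed exact Lagrangians $L^\gamma$ and $L_i^\gamma$ in $\tilde N$.

We use the following properties of Floer cohomology of closed exact spin Lagrangians in a Liouville domain \cite[Sections 8 and 12]{Se}. The groups $HF(L,L')$, with the triangle product, form a unital category which is independent of the regular data used. There is a natural invariant perfect pairing of $HF(L,L')$ with $HF(L',L)$. The ring $HF(L,L)$ is $H^\ast(L;\Q)$, with the Poincar\'e pairing up to sign. An exact isotopy from $L$ to $L'$ gives an isomorphism in $HF(L,L')$, its {\em continuation class}, which counts disks with one corner and moving boundary condition. This class depends only on the homotopy class of the isotopy and respects concatenation. In our setting Lemma \ref{l:confine} keeps all these curves inside the domain.

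Using deck transformations, form the unital algebra
$$
A_\Lambda=\bigoplus_\gamma HF(L^0,L^\gamma),
$$
where $\gamma$ runs over $0$ and the degrees $\pm\gamma_c$. Let $W_\Lambda$ be the dual alphabet. The summand $\gamma=0$ is $H^\ast(\Lambda;\Q)$. The Lagrangians $L^0$ and $L^{\pm\gamma_c}$ meet in one point. So the corresponding summand has dimension one if $c$ is transverse. It vanishes if $c$ is a birth-death chord, since a small exact isotopy then separates the two Lagrangians. For chord generic $\Lambda$ we obtain the letters of the introduction.

A sum of at most three degrees of letters vanishes if it vanishes modulo $4\Gamma$. Hence the disks in $K^{(2)}$ and $K^{(3)}$ correspond to strips and triangles in $\tilde N$ with boundary on the $L_i^\gamma$, up to deck transformations. In particular, the dual of the degree $\gamma$ part of $C_{ij}$ is the Floer complex of $(L_i^0,L_j^\gamma)$. Write $A_{ij}$ for the cohomology of the dual of $C_{ij}$. On cocycles which form an admissible word, $K^{(3)}$ is the cubic form of the triangle product.

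Isotopies through graphs give isomorphisms $L^\gamma\cong L_i^\gamma$ which commute with deck transformations. Conjugating with them gives isomorphisms
$$
\psi_{ij}\colon A_\Lambda\to A_{ij},
$$
defined only in non-zero degrees if $i=j$. They respect products and pairings. For $i\ne j$, the class $e_{ij}=\psi_{ij}(1)$ is the continuation class of any isotopy through parallel copies from $L_i^0$ to $L_j^0$.

A frame with alphabet $W$ and dual algebra $A$ likewise gives isomorphisms $\psi'_{ij}\colon A\to A_{ij}$. We call it {\em normal} if there is $e\in A$ with $\psi'_{ij}(e)=e_{ij}$ for all $i\ne j$.

\begin{lma}\label{l:normal}
There is a frame with alphabet $W_\Lambda$ which induces the maps $\psi_{ij}$. Every normal frame is of this kind after a degree preserving isomorphism $W\cong W_\Lambda$. In particular, normal frames are unital.
\end{lma}

\begin{proof}
For each unordered pair $i\ne j$, split the complex $C_{ij}$ as $W_\Lambda\oplus U_{ij}$ in a way which induces $\psi_{ij}$, and give $C_{ji}$ the dual splitting. For $i=j$, split the letters of type $q$ and give those of type $p$ the dual splitting. This is a frame because the $\psi_{ij}$ respect products and pairings.

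Given a normal frame, put $\rho_{ij}=\psi_{ij}^{-1}\psi'_{ij}$. These maps preserve pairings, and they preserve the cubic forms on admissible words. Therefore
$$
\rho_{ik}(ab)=\rho_{ij}(a)\rho_{jk}(b)
$$
if $i,j,k$ are distinct, and also if $i=j\ne k$ and $a$ has type $q$. Taking $a=e$ gives $\rho_{jk}(b)=\rho_{ik}(eb)$ for all distinct $i,j,k$. Since $S$ is infinite, $\rho_{jk}$ is independent of $j\ne k$. By symmetry it is independent of $k$. So the maps $\rho_{jk}$, $j\neq k$, all equal one algebra isomorphism $\rho$, and $e$ is the unit. Taking $i=j$ and $b=e$ shows that $\rho_{ii}=\rho$ in type $q$. The same follows in type $p$ by duality.
\end{proof}

\subsection{Independence of the system}\label{s:indep}
By Proposition \ref{p:model} and Lemma \ref{l:normal}, a system and a normal frame give a model in $\g(W_\Lambda)$.

\begin{lma}\label{l:indep}
Up to gauge transformations, this model depends only on $(\Lambda,N)$.
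\end{lma}

\begin{proof}
Take two systems with label sets $S_1$ and $S_2$, each with a normal frame. Suppose first that all their copies together are in general position. By Subsection \ref{s:J}, they extend to a system with label set $S_1\sqcup S_2$. The frames extend as well, because the splittings in Lemma \ref{l:normal} are chosen independently for different pairs of labels. Let $H$ be a model of the large system. Restriction to $S_1$ or $S_2$ is a homomorphism which commutes with $\tr$, so $H$ is a model of both given systems. The uniqueness in Proposition \ref{p:model} settles this case. In general, compare both systems with a third one in general position with each.
\end{proof}

We denote the model by $H(\Lambda,N)$.

\section{Deformations}\label{S:def}
We now compare nearby Legendrian submanifolds by using one system for both. The count of disks is then the same series, and only its grading changes.

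\begin{prp}\label{p:near}
Let $\Lambda$ be almost generic with convex neighborhood $N$. Let $\Lambda'$ be chord generic and sufficiently $C^\infty$-close to $\Lambda$, with convex neighborhood $N'\subset\inte N$. Then $H(\Lambda',N')$ and $H(\Lambda,N)$ are stably equivalent. If $\Lambda'=\Lambda$, they differ by a gauge transformation and a degree preserving linear isomorphism.
\end{prp}

\begin{proof}
Near each transverse chord of $\Lambda$ there is one chord of $\Lambda'$. Near a birth-death chord there are either no chords, or two chords $a,b$ of opposite parities. There are no other chords. Primes will denote objects belonging to $(\Lambda',N')$. Sending each point of $D'$ to the nearby point of $D$ defines a homomorphism $\pi\colon\Gamma'\to\Gamma$.

Choose a system for $(\Lambda',N')$ which is also one for $(\Lambda,N)$, see Subsection \ref{s:J}. Take its copies so $C^\infty$-close to $\Lambda'$ that each chord of $\Lambda'$ contributes exactly one corner of type $p$ and one of type $q$ to each $C_{ij}$, with the parities of its own letters. A corner of $\Gamma'$-degree $\gamma'$ has $\Gamma$-degree $\pi(\gamma')$, and its type is the same in both gradings. By Lemma \ref{l:confine}, applied to both neighborhoods, all words of $K$ have $\Gamma'$-degree in the monoid
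$$
M=\Gamma'_+\cap\pi^{-1}(\Gamma_+).
$$
Choose a normal frame $C=W'_S\oplus U'$ for $(\Lambda',N')$, and let $Q'$ be the quadratic part of $K$ of $\Gamma'$-degree $0$. Proposition \ref{p:model} gives $H'$ and $G$, with degrees in $M$, such that
\begin{equation}\label{e:near}
e^{\ad G}K=Q'+\tr H'.
\end{equation}
Here $H'$ represents $H(\Lambda',N')$.

Now regrade everything by $\pi$. A word of length two with $\Gamma$-degree $0$ and non-zero $\Gamma'$-degree is a labeling of $p_aq_b$ or $p_bq_a$, and is therefore odd. No such word occurs in $G$. So \eqref{e:near} is a gauge equivalence for the $\Gamma$-grading too.

If the chords $a,b$ are absent, then $H'$ is minimal for the $\Gamma$-grading, and we put $W=W'$, $U=U'$, and $H=H'$.

Suppose that they are present. At most one of $p_aq_b$ and $p_bq_a$ has degree in $\Gamma'_+$. So, after naming the chords suitably, the quadratic part of $H'$ of $\Gamma$-degree $0$ is $\kappa\,p_aq_b$ with $\kappa\in\Q$. By \eqref{e:near}, in the $\Gamma$-grading,
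$$
K^{(2)}=Q'+\kappa\tr(p_aq_b).
$$
By Subsection \ref{s:normal}, $C_{ij}$ is acyclic in the degree of a birth-death chord. Hence $\kappa\ne0$. Write $W'=W\oplus U''$, where $U''$ is spanned by $q_a,q_b,p_a,p_b$. Lemma \ref{l:split}, without labels, gives
$$
H'\sim\kappa\,p_aq_b+H
$$
with $H\in\g(W)$ minimal. We put $U=U'\oplus U''_S$.

In both cases $H'$ is stably equivalent to $H$, since $\kappa$ can be scaled to $1$. Also $K\sim K^{(2)}+\tr H$ in the $\Gamma$-grading. By Lemma \ref{l:split}, $K^{(3)}|_{U=0}=\tr H^{(3)}$. Thus $C=W_S\oplus U$ is a frame, with model $H$.

It remains to see that this frame is normal for $(\Lambda,N)$. It agrees with the original frame on letters of type $x$, so it suffices to show that $e_{ij}=e'_{ij}$. The linear isotopy of graphs over $\Lambda'$ from copy $i$ to copy $j$ is also an isotopy through parallel copies of $\Lambda$. We may therefore compute both classes with this moving boundary condition, using almost complex structures of contact type along both $\pa N$ and $\pa N'$. The boundary of a contributing disk lifts to a closed loop in $T'$, so the disk lies in $N'$ by Lemma \ref{l:confine}. The two counts agree. By Lemmas \ref{l:normal} and \ref{l:indep}, $H$ represents $H(\Lambda,N)$ after a degree preserving linear isomorphism.

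If $\Lambda'=\Lambda$, then $\pi$ is the identity and $H=H'$, which gives the last statement.
\end{proof}

\section{Proofs}\label{S:proofs}

\begin{proof}[Proof of Theorem \ref{t:1}]
Let $H=H(\Lambda,N)$. Any two convex neighborhoods contain a third in their interiors. So (a) follows from Lemma \ref{l:indep} and from Proposition \ref{p:near} with $\Lambda'=\Lambda$.

Words in $\g(W_\Lambda)$ without letters $p$ contain only letters $x$. Since $H$ is minimal and $H^{(3)}$ is the cubic form of $A_\Lambda$, the first part of (b) follows.

For the rest, take a system whose copies are so close to $\Lambda$ that $U$ has only letters of type $x$. Restrict the relation $K\sim K^{(2)}+\tr H$ to one label. On the left we get the count of disks with one positive puncture on that copy. This is its Chekanov--Eliashberg differential, with the signs of Subsection \ref{s:signs} and with homology classes set to $1$. On the right we get $H_1|_{x=0}$. The restricted gauge transformation is generated by words with one $p$ and no $x$, which we may regard as words in $\g(W_\Lambda)$. Applying the corresponding gauge transformation to $H$ makes the two sides equal. This proves (b).

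Given $k$ pieces, choose labels $1,\dots,k$, and restrict the same relation to words in which the label $r$ occurs only at vertices of the $r$-th piece. No letters of type $x$ remain, since they join a component to another copy of itself. On the left we get the count of admissible disks on the link formed by the $r$-th piece of the $r$-th copy, $1\le r\le k$. On the right we get the admissible part of $H|_{x=0}$. This proves (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
Independence of choices is part of Theorem \ref{t:1}(a). Let $\Lambda_t$, $0\le t\le1$, be a generic Legendrian isotopy with chord generic ends, and choose a convex neighborhood $N_t$ for each $t$. By Proposition \ref{p:near}, each $t$ has a neighborhood in which the Hamiltonians of all chord generic members are stably equivalent to $H(\Lambda_t,N_t)$. The chord generic members are dense and $[0,1]$ is connected, so the theorem follows.
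\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ss}]
Define $\V(W)$ for any alphabet as in the introduction, with no condition on degrees. A word of $\g(W)$ either contains a letter $p$ or contains only letters $x$. In both cases, taking the bracket with it does not lower the number of letters $p$. It does not lower the weight either. So $\g(W)$ acts on $\V(W)$ by filtered maps, and $\{H,\cdot\}$ is a differential. We check the three operations of Definition \ref{d:stable}.

For a gauge transformation, $\ad G$ does not lower action and raises order by at least $\eta$. There are finitely many words of given weight with action above a given bound. Hence $e^{\ad G}$ converges to a filtered automorphism of $\V(W)$, which intertwines the differentials. Operation (ii) clearly gives a filtered isomorphism.

For a stabilization, $\{p_aq_b,\cdot\}$ acts through an acyclic differential on the four new letters. Extend a type preserving contraction of it to a derivation $h$ which kills $W$. Then $h$ anticommutes with $\{H,\cdot\}$. So the anticommutator of $h$ with the total differential multiplies each word by its number of new letters, and both operators preserve this number. Dividing $h$ by it exhibits the old complex as a filtered deformation retract of the new one.
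\end{proof}

\begin{rmk}
Add letters $\bar x$ whose pairing is minus that of the letters $x$. Then $f\mapsto\tilde f=f(q,p,x)-f(0,0,\bar x)$ respects brackets. The letters $p$ and $\tau=x-\bar x$ are momenta conjugate to $q$ and $t=(x+\bar x)/2$, and $\tilde f$ vanishes at $p=\tau=0$. So $\tilde H$ is a pre-Calabi--Yau structure in the sense of \cite{KTV}, and its commutative quotient is a homotopy Poisson structure in the variables $q,t$. Theorem \ref{t:2} is thus an analogue, in all dimensions, of the invariance conjectured in \cite{Ng2} for the structure defined there. We make no claim about that conjecture itself.
\end{rmk}

\appendix

\section{}\label{A:A}
This appendix constructs the neighborhoods used in Section \ref{S:ham}.

\begin{lma}\label{l:nbhd}
If $\Lambda$ is almost generic, then $\bar\Lambda$ has arbitrarily small convex neighborhoods.
\end{lma}

\begin{proof}
We first find, near each multiple point, a primitive $\lambda_0$ of $\omega$ whose Liouville field $Z_0$ is tangent to all branches, vanishes at the point, and has a linearization with positive eigenvalues.

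At a double point, choose cotangent coordinates $(\xi,\upsilon)$ in which one branch is the zero section and the other is the graph of $dF$. After a change of base coordinates, $F=\sum\pm\xi_k^2$ or $F=\xi_1^3+\sum_{k>1}\pm\xi_k^2$. Take
$$
Z_0=\sum_k\bigl(w_k\xi_k\pa_{\xi_k}+(1-w_k)\upsilon_k\pa_{\upsilon_k}\bigr),
$$
with $w_k=\frac13$ for a cubic variable and $w_k=\frac12$ otherwise. At a triple point in a surface, make two branches the coordinate axes. The third is then the graph of a local diffeomorphism, and reparameterizing one axis makes it a line. The radial primitive of $\omega$ from the Poincar\'e lemma has a radial Liouville field, with linearization $\frac12\operatorname{id}$.

Let $\lambda_1$ be the primitive of $\iota^\ast\omega$ whose Liouville field $Z_1$ is fiberwise radial, and let $\rho$ be the squared fiber norm on $T^\ast\Lambda$. Near $d\in D$ write $\iota^\ast\lambda_0=\lambda_1+dh$, with $h=0$ on the zero section. Both forms vanish at $d$, so $|h|\le C(r\sqrt\rho+\rho)$, where $r$ is the distance to $d$ in the base. The linearization of $Z_0$ has positive eigenvalues on the normal space of the zero section at $d$. So, for a suitable metric, $Z_0\rho\ge c\rho$ near $d$, with $0<c\le2$.

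For $\delta>0$, choose a logarithmic cut-off function $\chi$ on the base, equal to $1$ near $d$ and supported in this neighborhood, with $|d\chi|\le\delta/r$. The Liouville field of $\lambda_1+d(\chi h)$ is
$$
Z=(1-\chi)Z_1+\chi Z_0+hX,
$$
where $X$ is the vertical field dual to $d\chi$. We have $Z_1\rho=2\rho$ and $|h\,X\rho|\le2C\delta\rho+O(\rho^{3/2})$. Make this modification at every $d$, with $\delta$ small. Then $Z\rho\ge\frac c2\rho$ on $T=\{\rho<\epsilon\}$ for small $\epsilon$.

For small $\epsilon$, distinct points of $T$ with the same image lie where $\chi=1$. So the modified form descends to a form $\lambda_N$ on $\iota(T)$ which pulls back to zero on $\Lambda$. The closed form $\iota^\ast(\lambda-\lambda_N)$ restricts to $dz$ on $\Lambda$, so it has a primitive $\zeta$ which extends $z$. On a ball around a multiple point we have $\lambda-\lambda_0=d\zeta_0$, and $\zeta-\zeta_0\circ\iota$ is constant near each $d$ over that point. This gives \eqref{e:zeta}.

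Finally, let $\beta\colon[0,\infty)\to[0,1]$ be smooth, with $\beta(0)=1$, $\beta'<0$ on $(0,1)$, and $\beta=0$ on $[1,\infty)$. Put
$$
\Phi(y)=\sum_{\iota(u)=y}\beta(\rho(u)/\epsilon),\qquad N=\{\Phi\ge\tfrac12\}.
$$
Then $\Phi\ge1$ on $\bar\Lambda$. Where $\Phi=\frac12$, every non-zero summand lies strictly between $0$ and $1$, so $Z\Phi<0$. Hence $\pa N$ is smooth and $Z$ points outward.
\end{proof}

\section{}\label{A:B}
This appendix derives the properties of $K$ from the standard transversality, compactness, and gluing theorems for holomorphic polygons with transverse corners. A closely related setting, with immersed exact Lagrangians and negative punctures at their double points, is treated in \cite{CDGG}.

\subsection{Confinement}
Let $r$ be the function near $\pa N$ with $r=1$ on $\pa N$ and $Zr=r$, where $Z$ is the Liouville field of $\lambda_N$. A compatible almost complex structure $J$ has {\em contact type along $\pa N$} if $dr\circ J=-\lambda_N$ at the points of $\pa N$. The next lemma is a version of the integrated maximum principle \cite[Lemma 7.2]{AS}.

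\begin{lma}\label{l:confine}
Let $u$ be a disk of finite area, continuous at its boundary punctures, which is holomorphic for a domain dependent structure of contact type along $\pa N$. Suppose that its boundary lies in $\inte N$ and that its sides are lifted to $T$. Let $\gamma$ be the sum of the degrees of the jumps at the punctures. Then either $u$ lies in $N$ and $\gamma=0$, or $\A(\gamma)>0$.
\end{lma}

\begin{proof}
Along $\pa N$ we have $(dr\wedge\lambda_N)(v,Jv)=dr(v)^2+\lambda_N(v)^2$. Nearby, this expression is therefore at least $-C|r-1|\,\omega(v,Jv)$. Let $\chi$ equal $1$ on $N$, decrease to $0$ as a function of $r\in[1,1+\epsilon]$ with $|\chi'|\le2/\epsilon$, and vanish elsewhere. By \eqref{e:zeta} and Stokes' theorem,
\begin{align*}
\A(\gamma)&=\int u^\ast d(\lambda-\chi\lambda_N)\\
&\ge\int u^\ast\bigl((1-\chi)\omega\bigr)-2C\int_{u^{-1}\{1<r<1+\epsilon\}}u^\ast\omega.
\end{align*}
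Letting $\epsilon\to0$ shows that $\A(\gamma)$ is at least the area of the part of $u$ outside $N$. This area is positive unless $u$ lies in $N$. In that case $u$ lifts to the $\Gamma$-covering, so $\gamma=0$.
\end{proof}

\subsection{Almost complex structures}\label{s:J}
All structures are compatible with $\omega$, of contact type along $\pa N$, and cylindrical of contact type at infinity. In Section \ref{S:def} we also require contact type along $\pa N'$. These conditions define a contractible space. The proof of Lemma \ref{l:confine}, applied to a large Liouville subdomain of $P$, keeps all disks with a given word in a compact set. A system includes the following data.

\begin{itemize}
\item[(J1)] For each label $i$, a structure $J_i$ which is standard near the double points of the $i$-th copy, in coordinates where the branches are real analytic. We require regularity of the moduli spaces of $J_i$-holomorphic disks on this copy with one positive puncture and formal dimension at most $1$.
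\item[(J2)] For each cyclically ordered set of $m\ge2$ distinct labels, a domain dependent structure on the $m$-gons with these labels, equal to $J_i$ near the side labeled $i$. For $m=2$ it is invariant under translations of the strip. For $m\ge3$ it agrees with the structures of the strips on strip-like ends, and is consistent with gluing as in \cite[Section 9]{Se}. A disk with a mixed admissible word uses the structure of the polygon obtained by forgetting its pure punctures. We require regularity of all non-constant such disks.
\end{itemize}

By \cite[Proposition 2.3(2) and Remark 2.4]{EES}, the regularity in (J1) holds for fixed $J_i$ after an arbitrarily small perturbation of the copy. We may then move the copy and $J_i$ together by a small generic Hamiltonian diffeomorphism supported near the copy. This preserves (J1) and puts the copy in general position with countably many given ones.

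The data (J2) are chosen by induction on $m$. Since the labels are distinct, no labeled polygon has a rotational symmetry. So the construction of \cite[Section 9]{Se} can be carried out once for each cyclic ordering, without distinguishing a corner.

Generic choices are regular, by the usual argument. A non-constant disk maps no open set into $\pa N$ or $\pa N'$, since a complex line tangent to such a hypersurface lies in the kernel of the corresponding primitive. We may thus vary the structure freely near some interior point where the disk is immersed. For $m\ge3$ the variation can be localized in the domain. For $m=2$ one uses the regular points of \cite{FHS}. In both cases an element of the cokernel of the universal linearized operator vanishes on an open set, and hence everywhere.

The data for a set of labels are constrained only by the data for its subsets. Consequently, two systems whose copies are jointly in general position extend to a system on the union of their label sets.

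\subsection{Orientations}\label{s:signs}
The orientation and spin structure of $\Lambda$ assign to each corner $\xi$ a $\Z_2$-graded orientation line $o_\xi$, see \cite[Section 11]{Se} and \cite{AJ}. Let $u$ be a disk with corners $\xi_1,\dots,\xi_\ell$ at points $z_1,\dots,z_\ell\in S^1$, and let $D_u$ be its linearized operator. Capping off all corners gives an operator on the closed disk with an oriented spin boundary condition. Its determinant line has parity $n$ and is canonically oriented. This orients $\det D_u\otimes\bigotimes_k o_{\xi_k}$ without reference to a distinguished corner. These orientations are compatible with gluing, where the two lines at a node are contracted by the pairing which comes from the constant strip. For the moduli space $\mathcal M$ of $u$ we have
$$
\det T\mathcal M\otimes\det\mathfrak{sl}_2(\R)\cong\det D_u\otimes\bigotimes_kT_{z_k}S^1 .
$$

Let the letter $\xi$ span the rational line associated with the dual of $o_\xi$, tensored with an odd line which stands for the oriented line $T_{z_k}S^1$. A rigid disk then determines a generator of the tensor product of its letters, and rotation changes this generator by the Koszul sign. So the disk determines a signed cyclic word, which is odd by the dimension formula.

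Consider two rigid disks joined at a corner. The gluing isomorphisms, both for the determinant lines and for the spaces of marked points, are the identity on the factors belonging to the other corners. Hence the boundary orientation of the glued family is obtained by splicing the two words with the Koszul sign, and contracting the two letters at the node with a sign which depends only on those letters. This contraction is the pairing on $C$. The result does not depend on which disk is taken first, and for odd words this is the symmetry required in Subsection \ref{s:alph}. When one corner is regarded as an output, these are the usual orientations of Floer theory, as used in Subsection \ref{s:normal}.

\subsection{The master equation}

\begin{lma}\label{l:master}
Each admissible word has finitely many rigid disks, and their signed sum $K\in\g_S(C)$ satisfies $\{K,K\}=0$.
\end{lma}

\begin{proof}
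The area of a disk is determined by its word. By Gromov compactness for immersed boundary conditions \cite{EES,AJ}, a sequence of disks with a fixed admissible word has a subsequence which converges to a stable tree of disks. Exactness excludes spheres.

Suppose that the word is mixed. The limit consists of mixed components, which come from degenerations of the underlying polygon and from breaking of strips, and of trees of $J_i$-holomorphic bubbles attached to sides labeled $i$. We claim that each bubble is non-constant and admissible, with its positive corner at its root. Argue inward from the leaves. By induction, all special points of the bubble other than the root are negative corners. A constant bubble has equally many positive and negative corners. It would thus have at most two special points and be unstable. A non-constant bubble has positive area, so its root is a positive corner. The adjacent component then has a negative corner at this node, which completes the induction.

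A stable constant mixed component would now have at least three corners and would give a triple point of the copies. So all components are non-constant and admissible, and all nodes are corners. For a pure word the same induction applies, with the positive puncture as the root.

By regularity, no component has negative formal dimension. The formal dimension of the original disks is the sum of those of the components plus the number of nodes. Hence moduli spaces of dimension $0$ are finite, and the ends of those of dimension $1$ are pairs of rigid admissible disks joined at a corner. Conversely, by gluing at a transverse corner \cite{EES,Se}, each such pair whose glued word is admissible is exactly one end.

By Subsection \ref{s:signs}, the signed number of ends with a given word is its coefficient in $\frac12\{K,K\}$. This coefficient therefore vanishes. Finally, the degrees of the words of $K$ lie in $\Gamma_+$ by Lemma \ref{l:confine}.
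\end{proof}

\end{document}
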